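\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\dN}{\,\frac{dN}{N}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Large critical data for 2d Navier-Stokes]{Global solutions of the 2d Navier-Stokes equations for large data in weak $L^2$ and in the endpoint critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Navier-Stokes equations in the plane have a global solution, smooth for positive times, for every divergence free datum in $\dot B^{-1+2/p}_{p,\infty}$, $p<\infty$. This includes all data in $L^{2,\infty}$. No smallness is assumed, and the solution keeps the scaling symmetries of the datum. In the half-plane and in bounded domains with the no-slip condition we obtain global weak solutions whose initial vorticity is an arbitrary finite measure. We also show that randomized super-critical profiles almost surely generate discretely self-similar solutions.
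\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t u=\Delta u-\PP\dv(u\otimes u),\qquad x\in\R^2,\ t>0,\\
\dv u=0,\\
u(x,0)=f(x),
\end{array}\right.
\end{equation}
with $\PP$ the Leray projection, and its analogue in planar domains with $u=0$ on the boundary. If $u$ solves \eqref{NS}, then $\lambda u(\lambda x,\lambda^2t)$ solves it with datum $\lambda f(\lambda x)$. Among the spaces of data left invariant by this scaling are
\[
L^2\hookrightarrow L^{2,\infty}\hookrightarrow \dot B^{-1+\frac2p}_{p,\infty}\hookrightarrow BMO^{-1},\qquad 2<p<\infty .
\]
In the first of them, the identity
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\,ds=\|f\|_{L^2}^2
\end{equation}
gives global solutions for data of any size, by the work of Leray, Ladyzhenskaya and Lions-Prodi; see \cite{Te}. In the other three, a fixed point argument gives global solutions for small data, see Barraza \cite{Ba}, Cannone \cite{Ca} and Koch-Tataru \cite{KT}.

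Large data of infinite energy have been reached mainly in two ways. Gallagher and Planchon \cite{GP} treated $\dot B^{-1+2/p}_{p,q}$ with $p,q<\infty$, and Germain \cite{Ge} treated the closure of the Schwartz class in $BMO^{-1}$. Such a datum is the sum of an $L^2$ field and a small one, so that Calder\'on's splitting \cite{Cal} applies. This is false for $q=\infty$ and for $L^{2,\infty}$, where the datum may be large at every scale. The second way uses the maximum principle for the vorticity. It covers finite measures as initial vorticity in $\R^2$, see Giga-Miyakawa-Osada \cite{GMO} and Gallagher-Gallay \cite{GG}, but it is lost at a no-slip boundary. In the half-plane, Abe \cite{Ab} treated measures with small atomic part, and Dalibard and Gallay \cite{DG} a single point vortex of any circulation.

In three dimensions large data in the endpoint spaces are known to have global weak solutions, see Barker-Seregin-\v Sver\'ak \cite{BSS} and Albritton-Barker \cite{AB}. There the energy is super-critical, so the small scales carry a summable amount of it. In the plane each dyadic scale may carry the same amount. Even the planar analogue of the self-similar solutions of Jia and \v Sver\'ak \cite{JS} was obtained only recently, by Albritton-Guillod-Korobkov-Ren \cite{AGKR} and Gui-Liu-Xie \cite{GLX}, for homogeneous data with some regularity away from the origin. As far as we know, existence for general large data in $L^{2,\infty}(\R^2)$, or in the case $q=\infty$ left out in \cite{GP}, has been open, even for a short time.

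In this paper we prove global existence in all these spaces, and for arbitrary measures as initial vorticity in the presence of a boundary. In outline, our argument resembles the plan that Nahmod, Pavlovi\'c and Staffilani \cite{NPS} used for randomized data in $H^{-\alpha}(\T^d)$. One removes from $u$ a flow $v$ which has infinite energy but good $L^r$ bounds, proves an energy estimate for the difference $w=u-v$, and constructs $w$ by compactness. In \cite{NPS} the gain of integrability comes from randomization. For us it comes from truncating the Littlewood-Paley pieces of $f$, preceded by randomization when the profile is super-critical. Two steps of this plan fail at the endpoint and have to be replaced.

First, if $v$ is a heat flow, the term $w\cdot\nabla v$ produces a Gronwall factor of size $1/t$. We therefore let each frequency component of $v$ be transported by the lower frequencies of $w$. This is done through scalar equations whose $L^r$ bounds do not depend on $w$ at all. What remains of the coupling is a small multiple of the dissipation.

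Second, $w$ still has infinite energy. We only know that each dyadic block of $w(0)$ has $L^2$ norm at most some $a$. We estimate the energy with the weight $2^{-2\delta|j-\ell|}$ on the $j$-th block. The initial weighted energy is $O(a^2/\delta)$, so as long as it decreases, the blocks of $w$ are $O(a\delta^{-1/2})$. The cancellation behind \eqref{energy} survives up to an error which, relative to the dissipation, is $\delta$ times the size of the blocks. This is $O(a\delta^{1/2})$, and it is small if $\delta\ll a^{-2}$, however large $a$ is.

Several ingredients have precedents. Slowly varying weights are Tao's frequency envelopes \cite{Tao}. Moving an energy estimate slightly off its natural exponent goes back to Meyers \cite{Me} and Iwaniec-Sbordone \cite{IS}. Placing low-high interactions in the rough part of an ansatz is an idea used by Bringmann \cite{Br} and Deng-Nahmod-Yue \cite{DNY} for dispersive equations, and by Hairer-Rosati \cite{HR} for the stochastic Navier-Stokes equations. The commutator in Lemma \ref{lemR} is that of DiPerna-Lions \cite{DL}.

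\subsection{Organization of the paper}
Section \ref{s2} fixes notation and states the results. Section \ref{s3} constructs $v$. Section \ref{s4} sets up the difference equation, Section \ref{s5} proves the energy estimates, and Section \ref{s6} solves the difference equation. The main theorems are deduced in Section \ref{s7}.

\section{Notation and the statement of the main results}\label{s2}

\subsection{Notation}
All fields are real. We write $\|\cdot\|_q$ for the $L^q$ norm, $(\cdot,\cdot)$ for the $L^2$ or distributional pairing, and
\[
\tau(a,h,\psi)=\int (a\cdot\nabla h)\cdot\psi\,dx .
\]

Fix radial real functions $\varphi,\chi\in C_c^\infty(\R^2)$. We require that $\varphi$ be supported in $\{\frac12\le|\xi|\le2\}$ with $\int_0^\infty\varphi(\xi/N)^2\dN=1$ for $\xi\ne0$, and that $\chi$ be supported in $\{|\xi|\le\frac14\}$ and equal $1$ on $\{|\xi|\le\frac18\}$. For real $N>0$, let $P_N$ and $S_N$ be the multipliers with symbols $\varphi(\xi/N)$ and $\chi(\xi/N)$, and let $Q_N=\PP P_N$. Then $S_NQ_N=0$. For $2\le p<\infty$, the space $B_p=\dot B^{-1+2/p}_{p,\infty}(\R^2)$ consists of the tempered distributions $f$ with $\|S_Nf\|_\infty\to0$ as $N\to0$ and
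\[
\|f\|_{B_p}=\sup_{N>0}N^{\frac2p-1}\|P_Nf\|_p<\infty .
\]
A pair $g=(\lambda,O)\in(0,\infty)\times O(2)$ acts on fields by
\[
(gf)(x)=\lambda O^{-1}f(\lambda Ox),\qquad (gu)(x,t)=\lambda O^{-1}u(\lambda Ox,\lambda^2t).
\]
A field is \emph{$\lambda$-discretely self-similar} if $(\lambda,I)$ fixes it, and \emph{self-similar} if this holds for all $\lambda$.

The domain $D$ is $\R^2$, the half-plane $\R^2_+$, or a smooth bounded domain. Let $\mathcal V$ be the set of divergence free fields in $C_c^\infty(D)$ and $H$ its closure in $L^2$. Let $\PP$ be the orthogonal projection onto $H$, and $A=-\PP\Delta$ the Stokes operator, with domain $H^2\cap H_0^1\cap H$. It is self-adjoint and injective, and $\|A^{1/2}h\|_2=\|\nabla h\|_2$. Put $\|F\|_*=\|\nabla F\|_2$ if $D$ is unbounded, and $\|F\|_*=\|F\|_{H^1}$ otherwise. We use the following classical inequalities \cite{So,Te}, for $F\in H^1(D)$ and $h$ in the domain of $A$:
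\begin{equation}\label{classical}
\begin{gathered}
\|\nabla h\|_*\lesssim\|Ah\|_2,\qquad \|h\|_\infty^2\lesssim\|h\|_2\|Ah\|_2,\\
\|\PP F\|_*\lesssim\|F\|_*,\qquad \|F\|_4^2+\|F\|_{L^2(\partial D)}^2\lesssim\|F\|_2\|F\|_* .
\end{gathered}
\end{equation}
In $\R^2$ and $\R^2_+$ these homogeneous forms follow from the inhomogeneous ones by scaling.

For $j\in\Z$ let $\Pi_j=1_{[4^j,4^{j+1})}(A)$ and $H_j=\Pi_jH$. If $D$ is bounded, then $H_j=\{0\}$ for all sufficiently negative $j$. By \eqref{classical}, a unit vector $h\in H_j$ satisfies
\begin{equation}\label{bern}
\|h\|_4\lesssim2^{j/2},\quad \|h\|_\infty+\|h\|_*\lesssim2^j,\quad\|\nabla h\|_4\lesssim2^{3j/2},\quad\|\nabla h\|_*\lesssim4^j .
\end{equation}
Let $X$ be the space of sequences $h=(h_j)_{j\in\Z}$, $h_j\in H_j$, with $\|h\|_X=\sup_j\|h_j\|_2<\infty$. We identify $h$ with $\sum_jh_j$ whenever the sum converges. For $D=\R^2$ this identifies $X$ with the divergence free fields in $B_2$. By $L^\infty X$ we mean the sequences $b=(b_j)$ that are bounded in $L^\infty((0,\infty);H_j)$ uniformly in $j$. We write $b^n\rightharpoonup b$ if $b^n$ is bounded in $L^\infty X$ and $b^n_j\to b_j$ weak-$*$ for each $j$.

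\subsection{The randomization setup}
Fix $\lambda>1$, and define $\vartheta:\R^2\setminus\{0\}\to\T^2$ by $\vartheta(x)=(2\pi\log|x|/\log\lambda,\arg x)$. Let $(e_n)$ be the real trigonometric orthonormal basis of $L^2(\T^2)$. Let $l_n(\omega)$ be independent real random variables of mean zero with $\mathbb Ee^{sl_n}\le e^{cs^2}$ for all $s\in\R$ and all $n$. Given a profile $\Psi=\sum a_ne_n$ and a circulation parameter $\Gamma\in\R$, set
\begin{equation}\label{rand}
\Psi^\omega=\sum_n l_n(\omega)a_ne_n,\qquad f^\omega=\nabla^\perp(\Psi^\omega\circ\vartheta)+\Gamma\frac{x^\perp}{|x|^2}.
\end{equation}
This is the randomization of \cite{BT,NPS}, applied on the quotient of the punctured plane by the dilation $\lambda$.

\subsection{Main results}

\begin{theorem}[Existence in the plane]\label{main1}
Let $2\le p<\infty$ and let $f\in B_p$ be divergence free. Then \eqref{NS} has a solution $u$, smooth on $\R^2\times(0,\infty)$, with
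\begin{equation}\label{mainbound}
\sup_{t>0}\Big(\|u(t)\|_{B_p}+t^{\frac12-\frac1{2p}}\|u(t)\|_{2p}+t^{\frac12}\|u(t)\|_\infty\Big)\le C(p,\|f\|_{B_p}).
\end{equation}
It satisfies
\begin{equation}\label{mild}
u(t)=e^{t\Delta}f-\int_0^te^{(t-s)\Delta}\PP\dv(u\otimes u)(s)\,ds,
\end{equation}
where the integral converges absolutely in $L^p$, and $u(t)\to f$ in $\mathcal S'$ as $t\to0$. Moreover, $gu=u$ for every $g$ such that $gf=f$.
\end{theorem}

\begin{corollary}\label{cor}
Every divergence free $f\in L^{2,\infty}(\R^2)$ has a global solution as above, with $u-e^{t\Delta}f\in L^\infty((0,\infty);L^2)$. In particular, $u\in L^\infty((0,\infty);L^{2,\infty})$.
\end{corollary}

\begin{definition}\label{weak}
A global weak solution in $D$ with datum $f$ is a field $u$ with the following properties. For a.e.\ $t$, $u(t)$ lies in the closure of $\mathcal V$ for the norm $\|h\|_4+\|\nabla h\|_2$. Next,
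\begin{equation}\label{dyadic}
\sup_{T>0}\int_T^{2T}\big(\|\nabla u\|_2^2+\|u\|_4^4\big)\,dt<\infty .
\end{equation}
Finally, for all $\phi\in\mathcal V$ and $t>0$,
\begin{equation}\label{weakeq}
(u(t),\phi)+\int_0^t\big[(\nabla u,\nabla\phi)-\tau(u,\phi,u)\big]\,ds=(f,\phi).
\end{equation}
\end{definition}

The first property contains the no-slip condition. By \eqref{dyadic}, the integral in \eqref{weakeq} converges absolutely and is $O(t^{1/2})$.

\begin{theorem}[Existence with a boundary]\label{main2}
Let $D$ be the half-plane or a smooth bounded domain. For every vector field $f\in B_2$ there is a global weak solution in $D$ with datum $f$, and $\sup_t\|u(t)\|_X\lesssim1+\|f\|_{B_2}^2$. In particular, for every finite signed measure $\mu$ on $D$ there is a global weak solution with $\operatorname{curl}u(t)\to\mu$ in $\mathcal D'(D)$ as $t\to0$.
\end{theorem}

\begin{theorem}[Super-critical profiles]\label{main3}
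Let $0<\alpha<1$ and $\Psi\in H^{1-\alpha}(\T^2)$. Almost surely, \eqref{NS} with the datum $f^\omega$ in \eqref{rand} has a global $\lambda$-discretely self-similar solution, smooth for $t>0$. If $\Psi$ depends only on the angle, the solution is self-similar.
\end{theorem}

\begin{remark}
Before randomization, the velocity in Theorem \ref{main3} is only in $H^{-\alpha}_{loc}(\R^2\setminus\{0\})$, which is super-critical. We make no claim of uniqueness in any of these theorems. The numerical results in \cite{AGKR} suggest that it fails for large homogeneous data.
\end{remark}

\section{The flow of the small part of the data}\label{s3}

In this section $D=\R^2$, the datum $f\in B_p$ is nonzero and divergence free, and $r=2p\ge4$. Implicit constants may depend on $p$.

\subsection{Deterministic estimates}
Let $\Lambda=\|f\|_{B_p}$, $0<\varepsilon<1$ and $\eta=\varepsilon^2/\Lambda$. Define
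\[
\zeta_N=(P_Nf)\,1_{\{|P_Nf|\le\eta N\}},\qquad w^0=\int_0^\infty Q_N(P_Nf-\zeta_N)\dN .
\]

\begin{lemma}\label{split}
We have $f=\int_0^\infty Q_N\zeta_N\dN+w^0$, and
\[
\|\zeta_N\|_r\le\varepsilon N^{1-\frac2r},\qquad \|w^0\|_X\lesssim\varepsilon^{2-p}\Lambda^{p-1}.
\]
\end{lemma}

\begin{proof}
The identity holds because $Q_NP_Nf=P_N^2f$. From $\|P_Nf\|_p^p\le\Lambda^pN^{p-2}$ we get
\begin{gather*}
\|\zeta_N\|_{2p}^{2p}\le(\eta N)^p\Lambda^pN^{p-2}=\varepsilon^{2p}N^{2p-2},\\
\|P_Nf-\zeta_N\|_2^2\le(\eta N)^{2-p}\Lambda^pN^{p-2}=\varepsilon^{4-2p}\Lambda^{2p-2}.
\end{gather*}
Only $N\in[2^{j-1},2^{j+2}]$ contribute to the $j$-th block of $w^0$.
\end{proof}

A drift can move a function to low frequencies, where diffusion is slow. The next lemma restores the decay rate $N^2$ by means of a damping term which $Q_N$ annihilates.

\begin{lemma}\label{damp}
There is $\kappa=\kappa(r)>0$ with the following property. Let $\beta\in L^\infty(\R^2\times(0,\infty))$ be divergence free, $z(0)\in L^r$ and $F\in L^1_{loc}([0,\infty);L^r)$. Then
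\[
\partial_tz+\dv(\beta z)-\Delta z+\kappa N^2S_Nz=F
\]
has a unique mild solution $z\in C([0,\infty);L^r)$, and
\[
\|z(t)\|_r\le e^{-\kappa N^2t}\|z(0)\|_r+\int_0^te^{-\kappa N^2(t-s)}\|F(s)\|_r\,ds .
\]
\end{lemma}

\begin{proof}
Existence, uniqueness and continuous dependence on $(z(0),F)$ follow from Duhamel's formula for the heat equation, since $\|\nabla e^{t\Delta}\|_{L^r\to L^r}\lesssim t^{-1/2}$. We may thus assume that $z(0)$ and $F$ are smooth and compactly supported. Then $z\in C_tW^{1,r}$, and $\partial_tz,\nabla^2z\in L^r(\R^2\times(0,T))$ for all $T$ by maximal regularity.

Put $G(s)=|s|^{r-2}s$ and $V(s)=|s|^{r/2-1}s$, and test the equation with $G(z)$. The drift term vanishes, and we obtain
\begin{multline*}
\frac1r\frac d{dt}\|z\|_r^r+\frac{4(r-1)}{r^2}\|\nabla V(z)\|_2^2+\kappa N^2\|z\|_r^r\\
=\kappa N^2(G(z),z-S_Nz)+(G(z),F).
\end{multline*}
The kernel $K_N$ of $S_N$ is even and has integral $1$, so $(G(z),z-S_Nz)$ equals
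\[
\frac12\iint K_N(y)\,[G(z(x))-G(z(x-y))]\,[z(x)-z(x-y)]\,dx\,dy .
\]
We have $0\le(G(s)-G(s'))(s-s')\le C_r|V(s)-V(s')|^2$. Indeed, the quotient of the two expressions is homogeneous of degree zero and extends continuously to the unit circle. Therefore
\[
|(G(z),z-S_Nz)|\lesssim\|\nabla V(z)\|_2^2\int|y|^2|K_N(y)|\,dy\lesssim N^{-2}\|\nabla V(z)\|_2^2 .
\]
For small $\kappa$ this term is absorbed on the left, and H\"older's inequality finishes the proof.
\end{proof}

For $b\in L^\infty X$ the field $S_Nb$ is divergence free, and it is bounded by \eqref{bern}. We define $v$ through the system
\begin{equation}\label{zsys}
\left\{\begin{array}{l}
\partial_tz_N+(S_Nb)\cdot\nabla z_N-\Delta z_N+\kappa N^2S_Nz_N=-P_N\dv(v\otimes v),\\[2pt]
z_N(0)=\zeta_N,\qquad v=\displaystyle\int_0^\infty v_N\dN,\qquad v_N=Q_Nz_N .
\end{array}\right.
\end{equation}
There is no pressure in \eqref{zsys}, so Lemma \ref{damp} applies to each component of $z_N$. Let
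\[
\|v\|_{\mathcal K}=\sup_{t>0}\big(t^{\frac12-\frac1r}\|v(t)\|_r+t^{\frac12}\|v(t)\|_\infty\big).
\]

\begin{proposition}\label{propv}
There are $\varepsilon_0,C_0>0$, depending only on $p$, such that the following holds for $\varepsilon\le\varepsilon_0$. For every $b\in L^\infty X$, the system \eqref{zsys} has exactly one solution with $\|v\|_{\mathcal K}\le C_0\varepsilon$. It satisfies
\begin{equation}\label{zbound}
\|z_N(t)\|_r\lesssim\varepsilon N^{1-\frac2r}(1+N^2t)^{-1+\frac1r},
\end{equation}
with a constant independent of $b$. If $b^n\rightharpoonup b$, then $z^n_N(t)\to z_N(t)$ in $L^r$ for all $N$ and $t$.
\end{proposition}

\begin{proof}
Given $\bar v$ with $\|\bar v\|_{\mathcal K}<\infty$, solve for $z_N$ with $\bar v$ in place of $v$ on the right side. The solution is jointly measurable in $(N,x,t)$, since it is a limit of Duhamel iterates. The source is bounded in $L^r$ by $CNt^{-1+1/r}\|\bar v\|_{\mathcal K}^2$, and
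\[
N\int_0^te^{-\kappa N^2(t-s)}s^{-1+\frac1r}\,ds\lesssim N^{1-\frac2r}(1+N^2t)^{-1+\frac1r}.
\]
Lemmas \ref{split} and \ref{damp} thus give \eqref{zbound} with $\varepsilon+\|\bar v\|_{\mathcal K}^2$ in place of $\varepsilon$. We have $\|Q_Nz\|_r+N^{-2/r}\|Q_Nz\|_\infty\lesssim\|z\|_r$. Since $r>2$, integration in $N$ gives $\|v\|_{\mathcal K}\lesssim\varepsilon+\|\bar v\|_{\mathcal K}^2$. In the same way,
\[
\|v-v'\|_{\mathcal K}\lesssim(\|\bar v\|_{\mathcal K}+\|\bar v'\|_{\mathcal K})\|\bar v-\bar v'\|_{\mathcal K}.
\]
Hence $\bar v\mapsto v$ is a contraction of a ball of radius $C_0\varepsilon$, uniformly in $b$.

The iteration started from $\bar v=0$ converges uniformly in $b$, so it suffices to prove the last assertion for each iterate. Suppose that $\bar v^n(t)\to\bar v(t)$ in $L^r\cap L^\infty$ for every $t>0$, with all these fields in the ball. Then the sources converge in $L^1((0,T);L^r)$. Fix $N$. By \eqref{bern}, $\beta^n=S_Nb^n$ tends to $\beta=S_Nb$ weak-$*$ in $L^\infty_{x,t}$. Consider
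\[
d^n(t)=\int_0^te^{(t-s)\Delta}\dv\big((\beta^n-\beta)z_N\big)\,ds .
\]
The gradient of the heat kernel at time $s$ has $L^{r'}$ norm $Cs^{-1/2-1/r}$, which is integrable at $0$. Hence $d^n(x,t)\to0$ for every $x$. Taking absolute values inside the integral gives a majorant in $L^r_x$ that does not depend on $n$. So $\|d^n(t)\|_r\to0$.

By Duhamel's formula and Fatou's lemma, the bounded function $Y(t)=\limsup_n\|z_N^n(t)-z_N(t)\|_r$ satisfies
\[
Y(t)\le C\int_0^t(1+(t-s)^{-1/2})Y(s)\,ds .
\]
Therefore $Y=0$. Dominated convergence in $N$ gives $v^n(t)\to v(t)$ in $L^r\cap L^\infty$, which completes the induction.
\end{proof}

\subsection{Probabilistic estimates}

\begin{proposition}\label{prob}
Let $0<\alpha<1$, $\Psi\in H^{1-\alpha}(\T^2)$ and $2/(1-\alpha)<p<\infty$. Then $f^\omega\in B_p$ almost surely.
\end{proposition}

\begin{proof}
By \cite[Lemma 3.1]{BT}, $\|\sum c_nl_n\|_{L^q_\omega}\lesssim\sqrt q\,\|c\|_{\ell^2}$ for $2\le q<\infty$. The $e_n$ are uniformly bounded, so $\mathbb E\|(1-\Delta)^{(1-\alpha)/2}\Psi^\omega\|_q^q<\infty$ for all such $q$. Fix $\gamma\in(2/p,1-\alpha)$. By Sobolev embedding, $\Psi^\omega\in C^\gamma$ almost surely.

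For such $\omega$ the function $\psi=\Psi^\omega\circ\vartheta$ is bounded, and
\[
|\psi(x-y)-\psi(x)|\le C_\omega\min\{1,(|y|/|x|)^\gamma\}.
\]
Since $\gamma p>2$, this gives $\|\psi(\cdot-y)-\psi\|_p\le C_\omega|y|^{2/p}$. The kernel of $P_N\nabla$ has mean zero, and so $\|P_N\nabla\psi\|_p\le C_\omega N^{1-2/p}$. Also $\|S_N\nabla\psi\|_\infty\le C_\omega N$. Finally, $x^\perp/|x|^2\in B_2\subset B_p$, because its Fourier transform is $O(|\xi|^{-1})$.
\end{proof}

\section{The difference equation}\label{s4}

Let $D=\R^2$ and let $z_N,v_N$ be as in Proposition \ref{propv}. For $h$ and $\psi$ in the algebraic sum of the $H_j$, define
\begin{equation}\label{defR}
R_t(h,\psi)=\int_0^\infty\big[\tau(v_N,h,\psi)+\tau(h,v_N,\psi)+\tau(S_Nh,Q_N\psi,z_N)\big]\dN .
\end{equation}
The last term removes the transport that was put into \eqref{zsys}. If $D\ne\R^2$, we take $v=0$ and $R=0$. In all cases set
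\[
T_t(h,\psi)=\sum_i\tau(b_i(t),h,\psi).
\]
The \emph{difference equation with drift $b$} is the linear system
\begin{equation}\label{diff}
(\partial_tw_k,\psi)+(Aw_k,\psi)+\sum_j(T_t+R_t)(w_j,\psi)=0,\qquad w_k(0)=w_k^0,
\end{equation}
for $k\in\Z$ and $\psi\in H_k$. We will see that $v+w$ solves the Navier-Stokes equations when $b=w$. In this section we estimate the two forms.

\begin{lemma}\label{proj}
Let $a\in H_i$ and $k\le i$. If $\|F\|_2\le L$ and $\|F\|_*\le2^kL$, then $|(a,F)|\lesssim2^{-(i-k)/2}L\|a\|_2$.
\end{lemma}

\begin{proof}
Write $a=Aa'$ with $a'\in H_i$, and let $G=\PP F$. Then
\[
(a,F)=(-\Delta a',G)=(\nabla a',\nabla G)-\int_{\partial D}\partial_na'\cdot G .
\]
By \eqref{classical} and \eqref{bern}, we have $\|\nabla a'\|_2\lesssim2^{-i}\|a\|_2$ and $\|\nabla a'\|_{L^2(\partial D)}\lesssim2^{-i/2}\|a\|_2$. Likewise, $\|\nabla G\|_2\lesssim2^kL$ and $\|G\|_{L^2(\partial D)}\lesssim2^{k/2}L$.
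\end{proof}

\begin{lemma}\label{lemT}
For unit vectors $a\in H_i$, $h\in H_j$ and $\psi\in H_k$,
\[
|\tau(a,h,\psi)|\lesssim2^{j+k}\,2^{-|j-k|/2}\,2^{-|i-\max(j,k)|/2}.
\]
Consequently $T_t$ is well defined and antisymmetric, and
\[
|T_t(h,\psi)|\lesssim\|b(t)\|_X\,2^{j+k-|j-k|/2}.
\]
\end{lemma}

\begin{proof}
Since $\tau(a,h,\psi)=-\tau(a,\psi,h)$, we may assume $j\le k$. The claimed bound is then $L2^{-|i-k|/2}$, where $L=2^{3j/2+k/2}$. If $i\le k$, it follows from
\[
|\tau(a,h,\psi)|\le\|a\|_4\|\nabla h\|_4\|\psi\|_2\lesssim2^{i/2+3j/2}.
\]
If $i>k$, write $\tau(a,h,\psi)=(a,F)$ with $F_l=\partial_lh\cdot\psi$. By \eqref{bern},
\begin{gather*}
\|F\|_2\le\|\nabla h\|_4\|\psi\|_4\lesssim L,\\
\|\nabla F\|_2\lesssim\|\nabla h\|_4\|\nabla\psi\|_4+\|\nabla^2h\|_2\|\psi\|_\infty\lesssim2^kL .
\end{gather*}
Thus $\|F\|_*\lesssim2^kL$, since $k$ is bounded below when $D$ is bounded. Now apply Lemma \ref{proj}.
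\end{proof}

\begin{lemma}\label{lemR}
Let $D=\R^2$. For unit vectors $h\in H_j$ and $\psi\in H_k$,
\[
|R_t(h,\psi)|\lesssim\varepsilon\,2^{j+k-|j-k|/p},
\]
uniformly in $t$ and $b$. If $b^n\rightharpoonup b$, then $R^n_t\to R_t$ in norm on $H_j\times H_k$ for every $t$.
\end{lemma}

\begin{proof}
Let $1/q+1/r=1/2$, and recall that $2/r=1/p$. Bernstein's inequality and \eqref{zbound} give
\[
\|\nabla h\|_q\lesssim2^{j(1+1/p)},\qquad\|\nabla\psi\|_q\lesssim2^{k(1+1/p)},\qquad\|z_N\|_r\lesssim\varepsilon N^{1-1/p}.
\]
Write $h=\beta+h'$ with $\beta=S_Nh$. After integration by parts, the integrand in \eqref{defR} is $I_N+J_N$, where
\begin{align*}
I_N&=(v_N\cdot\nabla\beta+C_N,\psi),\qquad C_N=\beta\cdot\nabla Q_Nz_N-Q_N(\beta\cdot\nabla z_N),\\
J_N&=-\tau(v_N,\psi,h')-\tau(h',\psi,v_N).
\end{align*}

The kernel of $Q_N$ is $\mathsf k_N=N^2\mathsf k(N\cdot)$, with $\mathsf k$ a matrix of Schwartz functions. Since $\dv\beta=0$,
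\[
C_N(x)=\sum_l\int\big(\beta_l(x)-\beta_l(x-y)\big)\,\partial_l\mathsf k_N(y)\,z_N(x-y)\,dy .
\]
We have $\|\beta-\beta(\cdot-y)\|_q\le|y|\|\nabla\beta\|_q$ and $\int|y||\nabla\mathsf k_N|\,dy\lesssim1$. Hence $|I_N|\lesssim\|\nabla h\|_q\|z_N\|_r$.

The Fourier support of $v_N\cdot\nabla\beta+C_N$ lies in $\{N/4\le|\xi|\le9N/4\}$, and $\beta=0$ unless $2^j\le N/4$. So $I_N$ vanishes unless $2^j\lesssim N\sim2^k$. In that case
\[
\int|I_N|\dN\lesssim\varepsilon\,2^{j(1+1/p)}2^{k(1-1/p)}\lesssim\varepsilon\,2^{j+k-|j-k|/p}.
\]

Next, $|J_N|\lesssim\|\nabla\psi\|_q\|z_N\|_r$. We have $h'=0$ unless $N\le2^{j+4}$, and then $v_N\otimes h'$ has frequencies $O(2^j)$. So $J_N$ vanishes unless $N\lesssim2^j$ and $2^k\lesssim2^j$. In that case
\[
\int|J_N|\dN\lesssim\varepsilon\,2^{j(1-1/p)}2^{k(1+1/p)}\lesssim\varepsilon\,2^{j+k-|j-k|/p}.
\]

The form $R_t$ is linear in $(z_N)$. The same bounds, Proposition \ref{propv} and dominated convergence in $N$ prove the last assertion.
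\end{proof}

\section{Energy estimates for the difference equation}\label{s5}

Fix $0<\sigma\le\frac12$, and let
\[
C_\sigma=\sum_{n\in\Z}(1+|n|)2^{-\sigma|n|/2},\qquad c_\sigma=\min\Big\{\frac\sigma2,\frac1{4C_\sigma}\Big\}.
\]
In this section $T_t$ and $R_t$ are any bilinear forms, measurable in $t$, such that $T_t$ is antisymmetric and
\begin{equation}\label{hyp}
|T_t(h,\psi)|\le B\,2^{j+k-\sigma|j-k|},\qquad|R_t(h,\psi)|\le c_\sigma2^{j+k-\sigma|j-k|}
\end{equation}
for unit vectors $h\in H_j$, $\psi\in H_k$. The constant $B$ may be arbitrarily large. Put
\[
\delta=\frac{c_\sigma}{1+B}.
\]
Call a positive sequence $m=(m_j)$ \emph{admissible} if $m_j\le2^{\delta|j-k|}m_k$ for all $j,k$, and set
\[
\mathcal E_m(t)=\sum_jm_j^2\|w_j(t)\|_2^2,\qquad\mathcal D_m(t)=\sum_jm_j^24^j\|w_j(t)\|_2^2 .
\]
For $\ell\in\Z$ the sequence $m^\ell_j=2^{-\delta|j-\ell|}$ is admissible.

By a \emph{solution} of \eqref{diff} we mean a sequence $w_k\in H^1_{loc}([0,\infty);H_k)$ with $\mathcal E_{m^0}\in L^\infty(0,\infty)$ and $\mathcal D_{m^0}\in L^1(0,\infty)$ which satisfies \eqref{diff} for a.e.\ $t$. The series in \eqref{diff} then converges. Indeed, $\delta\le\sigma/2$, so Cauchy-Schwarz gives
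\begin{equation}\label{tail}
\sum_{|j|\ge J}2^{j+k-\sigma|j-k|}\|w_j\|_2\le C(k,\sigma)\,2^{-\sigma J/2}\,\mathcal D_{m^0}^{1/2},\qquad J\ge0 .
\end{equation}

\begin{theorem}\label{thE}
For every $w^0\in X$, the system \eqref{diff} has a unique solution. For all admissible $m$ and $0\le s\le t$,
\begin{equation}\label{EI}
\mathcal E_m(t)+\int_s^t\mathcal D_m\le\mathcal E_m(s).
\end{equation}
Let $M=(1+B)^{1/2}\|w^0\|_X$. Then, for all $t>0$,
\begin{gather}
\|w(t)\|_X\lesssim M,\label{Xb}\\
\|A^{\delta/2}w(t)\|_2\lesssim Mt^{-\delta/2},\qquad\int_t^{2t}\big(\|\nabla w\|_2^2+\|w\|_4^4\big)\lesssim M^2+M^4.\label{smooth}
\end{gather}
The constants depend only on $\sigma$ and $D$. For a.e.\ $t$, the series $\sum_jw_j(t)$ converges absolutely in $L^4$, and its gradient converges in $L^2$.
\end{theorem}

\begin{proof}
\emph{The energy inequality.} Let $w$ be a solution, and assume first that $m\le Cm^0$. Take $\psi=m_k^2w_k$ in \eqref{diff} and sum over $k$. By \eqref{hyp}, all sums converge absolutely in $L^1_t$. Using the antisymmetry of $T_t$, we find
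\[
\frac12\mathcal E_m'+\mathcal D_m\le\frac12\sum_{j,k}|m_k^2-m_j^2|\,|T_t(w_j,w_k)|+\sum_{j,k}m_k^2|R_t(w_j,w_k)| .
\]
With $n=|j-k|$, admissibility gives $m_k^2\le2^{\delta n}m_jm_k$ and
\[
|m_k^2-m_j^2|\le(2^{\delta n}-2^{-\delta n})m_jm_k\le2\delta n\,2^{\delta n}m_jm_k .
\]
Put $d_j=m_j2^j\|w_j\|_2$. The right side of the differential inequality is at most
\[
\sum_{j,k}(\delta B|j-k|+c_\sigma)2^{-\sigma|j-k|/2}d_jd_k\le c_\sigma C_\sigma\mathcal D_m\le\frac12\mathcal D_m .
\]
This proves \eqref{EI} for such $m$. For general $m$, apply it to the admissible sequence $\min(m,Cm^0)$ and let $C\to\infty$. Uniqueness follows by linearity.

\emph{Existence.} Restricting \eqref{diff} to $|j|,|k|\le J$ gives a linear ODE with bounded coefficients in a Hilbert space. Its solution obeys \eqref{EI} by the same computation. Moreover,
\begin{equation}\label{init}
\mathcal E_{m^\ell}(0)\le\|w^0\|_X^2\sum_j4^{-\delta|j|}\lesssim\delta^{-1}\|w^0\|_X^2\lesssim M^2\qquad\text{for every }\ell .
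\end{equation}
By \eqref{tail}, each block is bounded in $H^1_{loc}([0,\infty);H_k)$ uniformly in $J$. We pass to weak limits along a diagonal subsequence, and \eqref{tail} shows that the limit is a solution.

\emph{The bounds.} Since $\|w_\ell(t)\|_2^2\le\mathcal E_{m^\ell}(t)$, the bound \eqref{Xb} follows from \eqref{EI} and \eqref{init}.

Given $t$, choose $\ell$ with $4^{-\ell}\le t<4^{1-\ell}$. There is $s\in(0,t)$ with $\mathcal D_{m^\ell}(s)\lesssim4^\ell M^2$. The admissible sequence $m_j=2^{\delta(j-\ell)}$ satisfies $m_j^2\le(1+4^{j-\ell})(m^\ell_j)^2$. Hence $\mathcal E_m(s)\lesssim M^2$, and \eqref{EI} gives
\[
\sup_{[t,\infty)}\mathcal E_m+\int_t^\infty\mathcal D_m\lesssim M^2 .
\]
This contains the first bound in \eqref{smooth}. It also shows that on $[t,\infty)$ the field $\sum_{j>\ell}w_j$ is $O(M)$ in $L^\infty_tL^2_x$, with gradient $O(M)$ in $L^2_{x,t}$. By Ladyzhenskaya's inequality this field is $O(M)$ in $L^4_{x,t}$. For the remaining blocks, \eqref{bern} and \eqref{Xb} give
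\[
\sum_{j\le\ell}\|w_j\|_4\lesssim Mt^{-1/4},\qquad\sum_{j\le\ell}\|\nabla w_j\|_2\lesssim Mt^{-1/2}.
\]
This proves the second bound. The last assertion holds at every time at which $\mathcal D_m$ is finite, by \eqref{bern}.
\end{proof}

\section{Construction of solutions to the difference equation}\label{s6}

The bound \eqref{Xb} grows only like the square root of the size of the drift. This allows us to take $b=w$ for data of any size.

If $D=\R^2$, let $\sigma=1/p$. Fix $\varepsilon=\varepsilon(p)\le\varepsilon_0$ so small that Lemma \ref{lemR} gives the second bound in \eqref{hyp}, and let $w^0$ be as in Lemma \ref{split}. If $D\ne\R^2$, let $\sigma=1/2$ and let $w^0\in X$ be arbitrary.

\begin{theorem}\label{thC}
The system \eqref{diff} has a solution with $b=w$. It satisfies the conclusions of Theorem \ref{thE} with $B+M\lesssim1+\|w^0\|_X^2$. If $D=\R^2$, it can be chosen so that $gv=v$ and $gw=w$ whenever $gf=f$.
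\end{theorem}

\begin{proof}
Let $\mathcal C$ be the closed ball of radius $\rho$ in $L^\infty X$, with the product of the weak-$*$ topologies of the blocks. It is convex, compact and metrizable. By Lemma \ref{lemT}, \eqref{hyp} holds for all $b\in\mathcal C$ with the same constant $B=C\rho$, and hence with the same $\delta$. Let $\Phi(b)$ be the solution given by Theorem \ref{thE}. By \eqref{Xb},
\[
\|\Phi(b)\|_{L^\infty X}\le C_1(1+\rho)^{1/2}\|w^0\|_X .
\]
So $\Phi$ maps $\mathcal C$ into itself for $\rho=1+2C_1^2\|w^0\|_X^2$.

We show that $\Phi$ is continuous. Let $b^n\rightharpoonup b$ in $\mathcal C$ and $w^n=\Phi(b^n)$. By \eqref{tail} and \eqref{EI}, every subsequence has a further subsequence along which each block $w^n_j$ converges weakly in $H^1_{loc}([0,\infty);H_j)$, say to $w_j$. In particular $w_j^n(t)\to w_j(t)$ weakly for every $t$. Evaluation at a point is a bounded functional on $H_j$, by \eqref{bern}. Hence $w^n_j\to w_j$ pointwise and boundedly.

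Let $\psi\in H_k$. Dominated convergence gives $\partial_l\psi\cdot w^n_j\to\partial_l\psi\cdot w_j$ in $L^1_{loc}([0,\infty);L^2)$. Since $b^n_i\to b_i$ weak-$*$,
\[
\int_0^t\tau(b_i^n,w_j^n,\psi)\,ds=-\int_0^t\tau(b_i^n,\psi,w_j^n)\,ds\longrightarrow\int_0^t\tau(b_i,w_j,\psi)\,ds .
\]
By Lemma \ref{lemR}, also $R^n_s(w^n_j,\psi)\to R_s(w_j,\psi)$ for every $s$, boundedly. The sums over $i$ and $j$ converge uniformly in $n$, by Lemma \ref{lemT} and \eqref{tail}. The bounds on $\mathcal E_{m^0}$ and $\mathcal D_{m^0}$ pass to the limit. Thus $w$ is a solution with drift $b$, and $w=\Phi(b)$ by uniqueness. The Schauder-Tychonoff theorem now gives a fixed point of $\Phi$.

It remains to treat the symmetries when $D=\R^2$. Each $g$ maps $H_j$ into the sum of two consecutive blocks, whose indices differ from $j$ by a fixed amount. So $g$ is continuous for the convergence $\rightharpoonup$ and preserves the class in which solutions are sought. Let $\mathcal C'$ be the set of $b\in\mathcal C$ fixed by every $g$ that fixes $f$. It is closed and convex, and it contains $0$.

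Take $b\in\mathcal C'$ and $g=(\lambda,O)$ with $gf=f$. Then $g\zeta_N=\zeta_{\lambda N}$ and $gw^0=w^0$. The norm $\|\cdot\|_{\mathcal K}$ is invariant, so uniqueness in Proposition \ref{propv} gives $gz_N=z_{\lambda N}$ and $gv=v$. The series in \eqref{diff} converge absolutely, and their values do not change when each block is split in two. A change of variables therefore shows that $g\Phi(b)$ solves the same system as $\Phi(b)$, so the two coincide. Hence $\Phi(\mathcal C')\subset\mathcal C'$, and we may take the fixed point in $\mathcal C'$.
\end{proof}

\section{Proof of the main theorems}\label{s7}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $f\ne0$. Let $w$ be given by Theorem \ref{thC}, let $v$ solve \eqref{zsys} with $b=w$, and put $u=v+w$. This field has the required symmetries. Constants may now depend on $p$ and $\|f\|_{B_p}$. Let $q_0=2/(1-\delta)\in(2,r)$. By \eqref{smooth}, Sobolev embedding and Proposition \ref{propv},
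\begin{equation}\label{vw}
\sup_{t>0}t^{\frac12-\frac1{q_0}}\|w(t)\|_{q_0}+\|v\|_{\mathcal K}\le C .
\end{equation}

\emph{The equation.} Let $\psi$ be a divergence free Schwartz field whose Fourier transform has compact support away from $0$. Test \eqref{zsys} with $Q_N\psi$ and integrate in $N$. The damping term drops out because $S_NQ_N=0$, and we get
\[
\frac d{dt}(v,\psi)=(v,\Delta\psi)+\tau(v,\psi,v)+\int_0^\infty\tau(S_Nw,Q_N\psi,z_N)\dN .
\]
Only a compact range of $N$ contributes. Next, $\psi$ has finitely many nonzero blocks. For a.e.\ $t>0$ we have $\sum_j\|w_j\|_4<\infty$ and $\int\|v_N\|_r\dN<\infty$. So the series in \eqref{diff} can be summed, and
\begin{align*}
\frac d{dt}(w,\psi)={}&(w,\Delta\psi)+\tau(w,\psi,w)+\tau(v,\psi,w)+\tau(w,\psi,v)\\
&-\int_0^\infty\tau(S_Nw,Q_N\psi,z_N)\dN .
\end{align*}
Adding the two identities gives $\frac d{dt}(u,\psi)=(u,\Delta\psi)+\tau(u,\psi,u)$. Using $e^{(t-s)\Delta}\psi$ as a test field, we obtain for $0<t_0<t$
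\begin{equation}\label{mild0}
u(t)=e^{(t-t_0)\Delta}u(t_0)-\int_{t_0}^te^{(t-s)\Delta}\PP\dv(u\otimes u)\,ds .
\end{equation}
A priori this holds modulo polynomials. By \eqref{vw}, both sides lie in finite sums of spaces $L^q$ with $q<\infty$, so the polynomial is zero.

\emph{Regularity.} The kernel of $e^{t\Delta}\PP\dv$ is $t^{-3/2}K(x/\sqrt t)$ with $K\in L^1\cap L^\infty$. Hence
\begin{equation}\label{oseen}
\|e^{t\Delta}\PP\dv F\|_{q_2}\lesssim t^{-\frac12-\frac1{q_1}+\frac1{q_2}}\|F\|_{q_1},\qquad1\le q_1\le q_2\le\infty .
\end{equation}
Suppose that $u$ is bounded in $L^q+L^\infty$ on $[t_0,1]$, where $1/q=1/2-\theta$ and $0<\theta<1/2$. Then $u\otimes u$ is bounded in $L^{q/2}+L^\infty$. Let $\tilde\theta=\min(3\theta/2,1/2)$ and $1/\tilde q=1/2-\tilde\theta$. We have
\[
\frac12+\frac2q-\frac1{\tilde q}=1-2\theta+\tilde\theta<1 .
\]
So \eqref{mild0} and \eqref{oseen} bound $u$ in $L^{\tilde q}+L^\infty$ on $[t_1,1]$, for any $t_1>t_0$.

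Starting from $\theta=\delta/2$, finitely many such steps give $\|u(1)\|_\infty\le C$. The bound \eqref{vw} is scale invariant, so $\|u(t)\|_\infty\le Ct^{-1/2}$ for all $t$. Bounded mild solutions are smooth for positive times \cite[Section 4]{KNSS}. Interpolating the bounds for $w$ in $L^{q_0}$ and $L^\infty$, we also get $\|u(t)\|_{2p}\le Ct^{-1/2+1/(2p)}$.

\emph{The initial time.} We now know that $\|u\otimes u\|_p\le Cs^{-1+1/p}$ at time $s$. So the integral in \eqref{mild} converges absolutely in $L^p$. The fields $z_N$ and $w_j$ are continuous at $t=0$, in $L^r$ and $L^2$ respectively. By Lemma \ref{split},
\[
(u(t_0),e^{(t-t_0)\Delta}\psi)\to(f,e^{t\Delta}\psi)\qquad\text{as }t_0\to0 .
\]
Since $e^{t\Delta}f\in L^{2p}$, this turns \eqref{mild0} into \eqref{mild}. The pairing of the integral term with any Schwartz field is $O(t^{1/p})$, so $u(t)\to f$ in $\mathcal S'$. Finally,
\[
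\|P_N(u(t)-e^{t\Delta}f)\|_p\le CN\int_0^te^{-cN^2(t-s)}s^{-1+\frac1p}\,ds\le CN^{1-\frac2p},
\]
which completes the proof of \eqref{mainbound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By the weak Young inequality, $f\in B_3$ and $\|e^{t\Delta}f\|_3\le Ct^{-1/6}$. Apply Theorem \ref{main1} with $p=3$. Then \eqref{mainbound}, \eqref{mild} and \eqref{oseen} give $\|u(t)\|_3\le Ct^{-1/6}$. Using \eqref{oseen} again, with $q_1=3/2$ and $q_2=2$, we get
\[
\|u(t)-e^{t\Delta}f\|_2\le C\int_0^t(t-s)^{-2/3}s^{-1/3}\,ds\le C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We first turn $f$ into an element of $X$. Let $h\in H_j$ be a unit vector, extended by zero to $\R^2$. Let $\Delta_l$ be the Fourier projection onto $\{2^l\le|\xi|<2^{l+1}\}$. We bound $\|\Delta_lh\|_2$ as follows.
\begin{itemize}
\item If $D$ is bounded and $l<0$, then $\|\Delta_lh\|_2\lesssim2^l\|h\|_1\lesssim2^l$.
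\item If $l\ge j$, then $\|\Delta_lh\|_2\lesssim2^{j-l}$, because $h\in H_0^1(D)$.
\item In the remaining cases, Lemma \ref{proj} with $F=(\Delta_lh)|_D$ gives $\|\Delta_lh\|_2\lesssim2^{-(j-l)/2}$.
\end{itemize}
Hence $\sum_l\|\Delta_lh\|_2\lesssim1$. The pairing $(f,h)=\sum_l(\Delta_lf,\Delta_lh)$ is therefore represented by some $w_j^0\in H_j$, and $\|w^0\|_X\lesssim\|f\|_{B_2}$.

For $\phi\in\mathcal V$, \eqref{bern} gives $\|\Pi_j\phi\|_2\lesssim\min(2^j\|\phi\|_1,2^{-j}\|\nabla\phi\|_2)$, which is summable in $j$. It follows that $\sum_j(w^0_j,\phi)=(f,\phi)$.

Let $u=w$ be given by Theorem \ref{thC}. By Theorem \ref{thE}, it has the first two properties in Definition \ref{weak} and the stated bound in $X$. Take $\psi=\Pi_k\phi$ in \eqref{diff} and sum the series in $L^4$. This gives
\[
(w_k(t),\phi)+\int_0^t\big[(\nabla u,\nabla\Pi_k\phi)-\tau(u,\Pi_k\phi,u)\big]\,ds=(w^0_k,\phi).
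\]
Since $\sum_k\Pi_k\phi$ converges to $\phi$ in $H^1$, summation over $k$ yields \eqref{weakeq}.

If $\mu$ is a finite measure, take $f=\frac{x^\perp}{2\pi|x|^2}*\mu$. Then $|\hat f(\xi)|\lesssim|\mu|(D)/|\xi|$, so $f\in B_2$, and $\operatorname{curl}f=\mu$. Choosing $\phi=\nabla^\perp\phi_0$ with $\phi_0\in C_c^\infty(D)$ in \eqref{weakeq} gives $\operatorname{curl}u(t)\to\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The field $f^\omega$ is divergence free and $\lambda$-discretely self-similar. If $\Psi$ depends only on the angle, so does $\Psi^\omega$, and then $f^\omega$ is self-similar. By Proposition \ref{prob}, $f^\omega\in B_p$ almost surely for some finite $p$. Theorem \ref{main1} gives the result.
\end{proof}

\end{document}
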